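\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\title[A Lee--Yang theorem for instanton counting]{A Lee--Yang theorem for equivariant volumes of instanton moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Nekrasov's partition function is the generating series of the equivariant volumes of the moduli spaces of framed instantons on $\R^4$. We prove that all its zeros are real and negative, for every simple gauge group and all real parameters at which the volumes converge. As a consequence we compute its infinite volume limit at every theta angle $\theta\neq\pi$. The vacuum energy is proportional to $\cos(\theta/h)$, with $h$ the dual Coxeter number, and its only singularity in $\theta$ is a first order transition at $\theta=\pi$. The proof expresses the volumes as limits of partition functions of random height functions.
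\end{abstract}

\maketitle

\section{Introduction}

In this paper we locate the zeros of the instanton partition function of pure $N=2$ gauge theory. Let $G$ be a simple, simply connected complex group with maximal torus $T$ and dual Coxeter number $h$. The Uhlenbeck space $\M_k$ of framed $G$-instantons of charge $k$ on $\R^4=\C^2$ is an affine cone of dimension $2kh$, with an action of $\TT=T\times(\C^*)^2$. Its \emph{equivariant volume} at a real parameter $\xi=(a,\eps_1,\eps_2)$ is
\begin{equation}\label{gauss}
Z_k(\xi)=\frac{1}{(2\pi)^{2kh}}\int_{\M_k}e^{-\langle\mu,\xi\rangle}\frac{\omega^{2kh}}{(2kh)!},
\end{equation}
where $\mu$ is the moment map. These integrals converge on the cone
$$\cone=\{\xi:\ \eps_1>0,\ \eps_2>0,\ |\rho(a)|<\eps_1+\eps_2\text{ for all roots }\rho\},$$
and already for $k=1$ they converge for no other real $\xi$. Nekrasov's partition function~\cite{Nek} is
$$Z(q;\xi)=\sum_{k\geq0}Z_k(\xi)\,q^k,\qquad q=|q|e^{i\theta}.$$

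Much is known about the individual coefficients. For the classical groups Nekrasov and Shadchin~\cite{NS} wrote them as contour integrals, and Martens~\cite{Mar} derived the corresponding iterated residues from the integrals (\ref{gauss}) themselves. Their relation with the Seiberg--Witten prepotential was established, order by order in $q$, in~\cite{NY,NO} for $SU(n)$ and in~\cite{Bra,BE} in general. The convergence of the series has been studied for unitary groups in~\cite{FM,ABT,LF}. The physical quantity, however, is $\log Z$, and since Yang and Lee~\cite{YL} one knows that its behavior in an infinite volume limit is governed by the zeros of $Z$. Our main result says where these are.

\begin{theorem}\label{main}
For every $G$ and every $\xi\in\cone$ there are real numbers $0<\zeta_1\leq\zeta_2\leq\cdots$ such that
$$Z(q;\xi)=\prod_{j\geq1}\Big(1+\frac{q}{\zeta_j}\Big)\qquad\text{for all }q\in\C.$$
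With the constant $\kappa=\kappa(G)$ defined in (\ref{kappa}), they satisfy
$$\zeta_j\sim\left(\frac{\pi\eps_1\eps_2\,j}{h^2\kappa\sin(\pi/h)}\right)^{h}\qquad(j\to\infty).$$
\end{theorem}

Thus $Z_k$ is the $k$-th elementary symmetric function of a single positive sequence. In particular every minor of the Toeplitz matrix $(Z_{i-j})$ is non-negative, and $kZ_k^2\geq(k+1)Z_{k-1}Z_{k+1}$. For $q>0$ the instanton number, distributed according to $Z_kq^k/Z$, is a sum of independent Bernoulli variables.

The volume of space-time is $1/\eps_1\eps_2$, so it becomes infinite when $\xi$ is scaled to zero. Theorem~\ref{main} lets us take this limit for the summed series.

\begin{theorem}\label{theta}
For every $G$ and every $\xi\in\cone$,
$$\lim_{s\to0^+}s^2\eps_1\eps_2\log Z(q;s\xi)=h^2\kappa\,q^{1/h}$$
locally uniformly on $\C\setminus(-\infty,0]$, with the branches that are real for $q>0$.
\end{theorem}

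The vacuum energy density is therefore $-h^2\kappa|q|^{1/h}\cos(\theta/h)$ for $|\theta|<\pi$, and its periodic extension has a corner at $\theta=\pi$. We also show that the Nekrasov--Shatashvili limit $\eps_2\to0$ exists on the same slit plane (theorem~\ref{nslimit}).

The proof does not use the ADHM construction, and treats the exceptional groups along with the others. We equip the instantons with a Borel reduction along a line. By a theorem of Braverman~\cite{Bra} the resulting volumes satisfy the affine Toda recursion. We show that they recover $Z_k$ when the degree of the reduction tends to infinity. The key observation is then that an affine Cartan matrix, rescaled by its null vector, is the Laplacian of a weighted graph. This turns the recursion into a model of random height functions in which the instanton number is the height at one vertex. For such models the phase of the partition function is monotone in the boundary condition, and this excludes cancellation when $|\theta|<\pi$.

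\subsection{Organization}
Section~\ref{cones} recalls what we need about equivariant volumes, and section~\ref{heights} treats height functions. In section~\ref{borel} we introduce the spaces with a Borel reduction and prove that the zeros of $Z$ are negative. In section~\ref{counting} we complete the proofs of the two theorems above and discuss further consequences. The geometric argument that removes the reduction is postponed to appendix~\ref{appen}.

\subsection{Notation}
We use the following notation throughout.
$$\begin{array}{cl}
Q,\ \alpha_1,\dots,\alpha_r&\text{coroot lattice and simple coroots of }G\\[2pt]
(\cdot,\cdot)&\text{invariant form, with }(\alpha,\alpha)=2\text{ for short coroots}\\[2pt]
\alpha_*&\text{coroot of the highest root}\\[2pt]
\widehat Q=Q\oplus\Z\delta&\text{affine coroot lattice, with }(\delta,\cdot)=0\text{ and }\alpha_0=\delta-\alpha_*\\[2pt]
Q_+,\ \widehat Q_+&\text{non-negative spans of }\alpha_1,\dots,\alpha_r\text{ and of }\alpha_0,\dots,\alpha_r\\[2pt]
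|\alpha|&\sum k_i,\text{ for }\alpha=\sum k_i\alpha_i\\[2pt]
n_i,\ d_i&\delta=\sum_{i=0}^r n_i\alpha_i,\quad d_i=(\alpha_i,\alpha_i)/2
\end{array}$$
So $n_0=1$ and $\sum n_i=h$. We put
\begin{equation}\label{kappa}
\kappa=\prod_{i=0}^r(d_i/n_i)^{n_i/h},
\end{equation}
which equals $1$ for $SL_n$.

\section{Equivariant volumes of cones}\label{cones}

Fix a real $\xi$. An irreducible affine $\TT$-variety $X$ will be called \emph{conical} if $\C[X]$ is generated by weight vectors whose weights are positive on $\xi$. Its volume is the positive number
\begin{equation}\label{hilb}
\vol X=\lim_{t\to0^+}t^{\dim X}\sum_\chi\dim\C[X]_\chi\,e^{-t\chi(\xi)}.
\end{equation}
This is the equivariant multiplicity of $X$ at its vertex. It is a rational function of $\xi$, homogeneous of degree $-\dim X$, whose denominator is a product of weights of generators. It agrees both with the integral $\int_X1$ defined by localization and with the Gaussian integral (\ref{gauss}) for any equivariant embedding of $X$ in a Hermitian vector space with positive weights; see~\cite{Ros} and~\cite[\S4]{Bri}.

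The integral $\vol V=\int_V1$ is defined more generally when $V$ has a proper equivariant map to a conical variety, and it extends linearly to invariant cycles. We use two standard properties~\cite[\S\S2, 4]{Bri}.
\begin{enumerate}
\item[(V1)] The volume is preserved by proper equivariant push-forward of cycles. In particular it is non-negative on effective cycles, is $1$ on a point, and is $0$ on a projective variety of positive dimension.
\item[(V2)] If $f\neq0$ is a rational function of weight $\chi$ on $V$, then $\vol(\dv f)=\chi(\xi)\vol V$.
\end{enumerate}
They imply a form of B\'ezout's inequality.

\begin{lemma}\label{bezout}
Let $X$ be conical, and let $D\subset X$ be the common zero locus of a set of weight vectors in $\C[X]$ whose weights are at most $\Lambda$ on $\xi$. Then the components of $D$ of codimension $c$ have total volume at most $\Lambda^c\vol X$.
\end{lemma}

\begin{proof}
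We may assume that $c\geq1$ and that one of the functions, $f$, is not identically zero. Each component in question lies in a component of $\dv f$, where it has codimension $c-1$. By (V2) the components of $\dv f$ have total volume at most $\Lambda\vol X$. Now use induction on $c$.
\end{proof}

\section{Zeros of height partition functions}\label{heights}

Let $\Gamma$ be a finite connected oriented graph, possibly with multiple edges, with vertex set $V$ and an integer $c_e$ attached to each edge $e$. A \emph{height function} is a map $\eta:V\to\Z$ such that
$$\eta(v)-\eta(u)\in\{c_e,c_e+1\}\qquad\text{for every edge $e$ from $u$ to $v$}.$$
Fix two vertices $o,v_*$ and an integer $M\geq1$. Suppose given weights $w_v:\Z\to[0,\infty)$ that are \emph{quasi-periodic}: $w_v(j+M)=b_vw_v(j)$ for constants $b_v>0$.

\begin{lemma}\label{sector}
The Laurent polynomial
$$P(z)=\sum_{\eta(o)=0}z^{\eta(v_*)}\prod_{v\in V}w_v(\eta(v))$$
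is either identically zero or has no zeros in the sector $|\arg z|<\pi/M$.
\end{lemma}

Log-concavity of the height distribution of a random graph homomorphism to $\Z$ goes back to Kahn~\cite{Kah}. The induction below is in the spirit of that of Heilmann and Lieb for matchings~\cite{HL}.

\begin{proof}
Replacing $w_v(j)$ by $w_v(j)+tb_v^{j/M}$ and using Hurwitz's theorem as $t\to0^+$, we may assume that all weights are positive. As $P$ is real and $|z|^j$ can be absorbed in $w_{v_*}(j)$, it suffices to consider $z=e^{i\vartheta}$ with $0\leq\vartheta<\pi/M$.

For a non-empty $U\subset V$, call $\psi:U\to\Z$ \emph{admissible} if it extends to a height function, and in that case put
$$P_\psi(\vartheta)=\sum_{\eta|_U=\psi}e^{i\vartheta\eta(v_*)}\prod_{v\in V}w_v(\eta(v)).$$
We prove the following by descending induction on $|U|$. The lemma is the case $U=\{o\}$ of (a).
\begin{enumerate}
\item[(a)] $P_\psi$ does not vanish on $[0,\pi/M)$. It therefore has a continuous argument $\phi_\psi$ with $\phi_\psi(0)=0$.
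\item[(b)] If $\psi\leq\psi'$ are admissible on $U$, then $\phi_\psi\leq\phi_{\psi'}$.
\end{enumerate}
Both are clear for $U=V$. Whenever (a) holds, quasi-periodicity gives $\phi_{\psi+M}=\phi_\psi+M\vartheta$.

Let $U\neq V$, and let $v\notin U$ be any vertex adjacent to $U$. Write $(\psi,j)$ for the extension of $\psi$ that has value $j$ at $v$. Either one such extension is admissible, and its sum equals $P_\psi$, or two consecutive ones are, and $P_\psi=P_{(\psi,j)}+P_{(\psi,j+1)}$. In the second case $(\psi,j)\leq(\psi,j+1)\leq(\psi,j)+M$, so by induction
$$0\leq\phi_{(\psi,j+1)}-\phi_{(\psi,j)}\leq M\vartheta<\pi.$$
The two terms cannot cancel, which proves (a). We also obtain
\begin{equation}\label{between}
\min_j\phi_{(\psi,j)}\leq\phi_\psi\leq\max_j\phi_{(\psi,j)},
\end{equation}
where $j$ runs over the admissible values.

For (b), suppose first that some $u\in U$ with $\psi(u)<\psi'(u)$ has a neighbor $v\notin U$. The edge between them forces $j\leq j'$ whenever the extensions $(\psi,j)$ and $(\psi',j')$ to $v$ are admissible. By induction $\phi_{(\psi,j)}\leq\phi_{(\psi',j')}$ for all such pairs, and (\ref{between}) gives (b).

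Otherwise $\psi$ and $\psi'$ agree at all vertices adjacent to $V\setminus U$, so they have the same extensions to $V\setminus U$. Then $P_{\psi'}/P_\psi$ is a positive constant, multiplied by $e^{i\vartheta(\psi'(v_*)-\psi(v_*))}$ if $v_*\in U$. Again (b) holds.
\end{proof}

We shall take several limits of such polynomials. Let $\mathcal P$ be the closure, for coefficientwise convergence of power series, of the set of finite products $\prod(1+t_jq)$ with $t_j\geq0$. Such a product is bounded by $\exp(|q|\sum t_j)$, and $\sum t_j$ is its linear coefficient. By the theorems of Montel and Hurwitz, \emph{every element of $\mathcal P$ is an entire function all of whose zeros are real and negative}.

\section{Instantons with a Borel reduction}\label{borel}

\subsection{The spaces}\label{spaces}
We recall the construction of Braverman, Finkelberg and Gaitsgory~\cite[\S\S2--4, 9]{BFG}, always taking reduced structures. Let $x,y$ be coordinates on $\proj^1\times\proj^1$, of weights $\eps_1,\eps_2$. The dense open subset $\M_k^\circ\subset\M_k$ parametrizes $G$-bundles of charge $k$ that are trivialized along $x=\infty$ and $y=\infty$.

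Let $\mathcal G$ be Kashiwara's thick Grassmannian of $G$-bundles on the $y$-line with a formal trivialization at infinity. Let $\mathcal F\to\mathcal G$ be the $G/B$-bundle obtained by adding a reduction to a Borel subgroup $B\supset T$ at $y=0$. Then $\M_k^\circ$ is the space of maps of degree $k$ from the $x$-line to $\mathcal G$ that are \emph{based}, meaning that they send $\infty$ to the base point. For
$$\alpha=k\delta+\beta=\sum k_i\alpha_i\in\widehat Q_+,\qquad\beta\in Q,$$
let $\U_\alpha^\circ$ be the space of based maps of degree $\alpha$ to $\mathcal F$. It is irreducible of dimension $2|\alpha|$. Its points are bundles in $\M_k^\circ$ with a $B$-reduction of degree $\beta$ along $y=0$ that is standard at $x=\infty$.

Let $L_0,\dots,L_r$ be the completed fundamental representations of the affine Lie algebra, with highest weight vectors $v_i$. In Pl\"ucker coordinates a point of $\U_\alpha^\circ$ is a collection of $L_i$-valued polynomials
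$$\sigma_i(x)=x^{k_i}v_i+\text{terms of lower degree in }x,$$
and $\sigma_0$ describes the underlying map to $\mathcal G$. The ring $\C[\M_k]$ is generated by the coefficients of $\sigma_0$ together with those of the monic polynomial in $y$ whose roots give the $k$ jumping lines $y=\text{const}$. The affine variety $\U_\alpha\supset\U_\alpha^\circ$ has as coordinate ring the algebra generated over $\C[\M_k]$ by the coefficients of all the $\sigma_i$. For $k=0$ it is the space $\U_\beta$ of based quasi-maps of degree $\beta$ to $G/B$.

Since $G$ acts on $\M_k$, the function $Z_k$ is Weyl invariant. \emph{From now on we take $\xi\in\cone$ with $a$ dominant.} We normalize the sign of the $T$-action so that the coordinates on the big cell of $G/B$ have weights $\rho(a)$, $\rho>0$.

Then $\M_k$ and $\U_\alpha$ are conical. Indeed, near $x=\infty$ a based map lies in the big cell of $\mathcal F$, and its Taylor coefficients there have weights
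$$m\eps_1+\rho(a)\quad(\rho>0),\qquad m\eps_1+n\eps_2+\rho(a)\quad(\rho\text{ a root or }0),$$
with $m,n\geq1$. All of these are positive. The non-leading coefficients of $\sigma_i$ are polynomials without constant term in these Taylor coefficients and in the non-leading coefficients of the $v_i$-component of $\sigma_i$. The latter, and the remaining generators of $\C[\M_k]$, have weights that are positive multiples of $\eps_1$ or $\eps_2$. So we may put
$$Z_k=\vol\M_k,\qquad J_\alpha=\vol\U_\alpha,$$
with $J_\alpha=0$ for $\alpha\notin\widehat Q_+$.

\subsection{The Toda recursion}
For $\gamma\in Q$ let
$$E(k\delta+\gamma)=\tfrac12\eps_1(\gamma,\gamma)+(a,\gamma)+k\eps_2,\qquad c_i=d_i/\eps_1.$$

\begin{theorem}[Braverman]\label{toda}
We have $J_0=1$ and
\begin{equation}\label{rec}
E(\alpha)J_\alpha=\sum_{i=0}^rc_iJ_{\alpha-\alpha_i}.
\end{equation}
\end{theorem}

This is the non-stationary Toda equation of~\cite[Corollary 3.7]{Bra}, written coefficientwise. Our normalization is fixed by $\U_{\alpha_i}=\C^2$, which has weights $\eps_1$ and $E(\alpha_i)/d_i$. Geometrically, (\ref{rec}) is (V2) for the equation of the boundary of $\U_\alpha$; see~\cite[\S4]{BF}.

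We have $E(\alpha)>0$ for all non-zero $\alpha=k\delta+\gamma\in\widehat Q_+$. To see this, write $a=(\eps_1+\eps_2)a'$, so that
$$E(\alpha)=\eps_1\big[\tfrac12(\gamma,\gamma)+(a',\gamma)\big]+\eps_2\big[k+(a',\gamma)\big].$$
The point $a'$ lies in the fundamental alcove, so it is a shortest vector in $a'+Q$, and the first bracket is non-negative. The second is at least $k(1-(a',\alpha_*))$, which is positive for $k\geq1$. For $k=0$, the dominance of $a$ gives a constant $c>0$ with
\begin{equation}\label{quad}
E(\gamma)\geq c|\gamma|^2\qquad(\gamma\in Q_+).
\end{equation}
We can thus solve (\ref{rec}) as a sum of positive terms:
\begin{equation}\label{paths}
J_\alpha=\sum_{\alpha_{i_1}+\dots+\alpha_{i_N}=\alpha}\ \prod_{m=1}^N\frac{c_{i_m}}{E(\alpha_{i_1}+\dots+\alpha_{i_m})}.
\end{equation}

\subsection{Removing the reduction}
Braverman and Etingof~\cite{BE} showed that the generating series of the $J_\alpha$ and of the $Z_k$ have the same leading singularity as $\eps_2\to0$. We need to recover $Z_k$ exactly.

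\begin{theorem}\label{limit}
For every $K$ there is a sequence of elements $\beta\in Q_+$ along which
$$\frac{J_{k\delta+\beta}}{J_\beta}\longrightarrow Z_k\qquad\text{for all }k\leq K.$$
\end{theorem}

The reason is that the general fiber of $\U_{k\delta+\beta}\to\M_k$ is $\U_\beta$, and the bundles that are non-trivial on $y=0$ cause an error of lower order in $\beta$. The proof is given in appendix~\ref{appen}.

\subsection{Basic example}
Take $G=SL_2$ and $\xi=(0,1,1)$. Then (\ref{rec}) gives
$$J_{n\alpha_1}=\frac1{n!^2},\qquad\frac{J_{\delta+n\alpha_1}}{J_{n\alpha_1}}=\frac12+\frac{n+2}{2(n+1)^2}.$$
The limit $\frac12$ is the volume of $\M_1=\C^2\times(\C^2/\pm1)$, as it should be.

\subsection{The recursion as a height model}

\begin{proposition}\label{defect}
For every $\beta=\sum_{i\geq1}\beta_i\alpha_i\in Q_+$, the series $J_\beta^{-1}\sum_{k\geq0}J_{k\delta+\beta}\,q^k$ belongs to $\mathcal P$.
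\end{proposition}

\begin{proof}
We first discretize (\ref{rec}). Fix $\tau>0$ and $N\geq1$. A \emph{trajectory} is a sequence $\alpha(t)=\sum k_i(t)\alpha_i$, $0\leq t\leq N$, with $\alpha(0)=0$ and $k_i(t)-k_i(t-1)\in\{0,1\}$ for all $i$ and $t$. Let $J_\alpha^{\tau,N}$ be the sum, over the trajectories ending at $\alpha$, of
\begin{equation}\label{weight}
\prod_i(\tau c_i)^{k_i(N)}\ \prod_{t=1}^Ne^{-\tau E(\alpha(t))}.
\end{equation}
Separating the last step, and writing $\alpha_A=\sum_{i\in A}\alpha_i$, we get
$$e^{\tau E(\alpha)}J^{\tau,N}_\alpha=J_\alpha^{\tau,N-1}+\sum_{\emptyset\neq A\subset\{0,\dots,r\}}\Big(\prod_{i\in A}\tau c_i\Big)J^{\tau,N-1}_{\alpha-\alpha_A}.$$
Since $E(\alpha)>0$ for $\alpha\neq0$, induction on $|\alpha|$ shows that $J_\alpha^{\tau,N}$ has a limit as $N\to\infty$. Dividing the limiting equation by $\tau$ and comparing with (\ref{rec}), the same induction gives
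$$\lim_{\tau\to0}\lim_{N\to\infty}J^{\tau,N}_\alpha=J_\alpha.$$
It therefore suffices to show that for $N\geq|\beta|$ the polynomial $F(q)=\sum_kJ^{\tau,N}_{k\delta+\beta}q^k$, which has $F(0)>0$, does not vanish for $|\arg q|<\pi$.

Because $\delta=\sum n_i\alpha_i$ is orthogonal to every $\alpha_j$, we have
\begin{equation}\label{laplace}
E\Big(\sum_ik_i\alpha_i\Big)=\sum_{i<j}b_{ij}\Big(\frac{k_i}{n_i}-\frac{k_j}{n_j}\Big)^2+\sum_i\lambda_ik_i,
\end{equation}
where $b_{ij}=-\frac12\eps_1n_in_j(\alpha_i,\alpha_j)\geq0$ and the $\lambda_i$ are real. Let $M$ be a common multiple of the $n_i$. We construct a graph on which a trajectory is recorded by the heights
$$\eta(i,t)=Mk_i(t)/n_i.$$
Its main vertices are $o$ and the pairs $(i,t)$ with $0\leq i\leq r$ and $1\leq t\leq N$. We set $(i,0)=o$ and $v_*=(0,N)$. The weight of a height $\eta$ at $(i,t)$ is zero unless $l=n_i\eta/M$ is an integer. In that case it is $e^{-\tau\lambda_il}$, multiplied by $(\tau c_i)^l$ if $t=N$. These weights are quasi-periodic with period $M$. The vertex $o$ and the auxiliary vertices below have weight $1$. There are three kinds of edges.
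\begin{enumerate}
\item Join $(i,t-1)$ to $(i,t)$ by an oriented path of $M/n_i$ edges with $c_e=0$. In a height function of non-zero weight the increment along this path is $0$ or $M/n_i$, and each is realized in exactly one way.
\item For $i\geq1$, join $(0,N)$ to $(i,N)$ by two edges, with $c_e=M\beta_i/n_i$ and $c_e=M\beta_i/n_i-1$. These force $\alpha(N)=k\delta+\beta$, where $\eta(v_*)=Mk$.
\item If $b_{ij}>0$, join $(i,t)$ to $(j,t)$ by an oriented path of $2L$ edges, where $L=\lceil M^2/(\tau b_{ij})\rceil$, half with $c_e=0$ and half with $c_e=-1$. An increment $D$ along this path is realized in $\binom{2L}{L+D}$ ways.
\end{enumerate}
The polynomial of lemma~\ref{sector} for this graph is a non-zero polynomial in $q=z^M$, so it has no zeros with $|\arg q|<\pi$. Divide it by $\binom{2L}{L}$ for each path of the third kind, and let $M\to\infty$. The set of trajectories is finite and independent of $M$, and for each of them $D/M$ is fixed. By Stirling's formula
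$$\binom{2L}{L+D}\Big/\binom{2L}{L}\longrightarrow e^{-\tau b_{ij}(D/M)^2}.$$
By (\ref{laplace}) the weight of each trajectory tends to (\ref{weight}). The limit polynomial is thus $F$, and Hurwitz's theorem finishes the proof.
\end{proof}

As $\mathcal P$ is closed, proposition~\ref{defect} and theorem~\ref{limit} give
\begin{equation}\label{inP}
Z(q;\xi)\in\mathcal P.
\end{equation}

\section{Instanton counting}\label{counting}

\subsection{Physical background}
A gas of non-interacting instantons has partition function $e^{Z_1q}$, and hence a vacuum energy proportional to $\cos\theta$. In a strongly coupled gauge theory one expects instead several branches, which are exchanged at $\theta=\pi$ by a first order transition~\cite{Das,Wit}. The role of Lee--Yang zeros in the failure of the instanton expansion near such a transition is discussed by Stout~\cite{Sto}. In our setting (\ref{inP}) confines any such transition to $\theta=\pi$. To compute the energy, it remains only to estimate the size of the coefficients.

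\subsection{The infinite volume limit}

\begin{lemma}\label{growth}
$\displaystyle\lim_{k\to\infty}\big(k!^hZ_k\big)^{1/k}=A$, where $A=(h\kappa/\eps_1\eps_2)^h$.
\end{lemma}

\begin{proof}
We first compare $Z_k$ with $J_{k\delta}$. A general bundle in $\M_k^\circ$ is trivial on $y=0$, and then has a based reduction of degree $0$. So $\C[\M_k]\subset\C[\U_{k\delta}]$. Both varieties have dimension $2kh$, and (\ref{hilb}) gives $Z_k\leq J_{k\delta}$.

In the other direction, keep in the sum (\ref{paths}) for $J_{k\delta+\beta}$ only the paths through $k\delta$. By (\ref{quad}), $E(k\delta+\gamma)\leq E(\gamma)(1+k\eps_2/(c|\gamma|^2))$ for non-zero $\gamma\in Q_+$. Hence
$$\frac{J_{k\delta+\beta}}{J_\beta}\geq J_{k\delta}\prod_{m\geq1}\Big(1+\frac{k\eps_2}{cm^2}\Big)^{-1}\geq J_{k\delta}\,e^{-\pi\sqrt{k\eps_2/c}}.$$
By theorem~\ref{limit} the same bound holds for $Z_k$. So it suffices to prove the lemma with $J_{k\delta}$ in place of $Z_k$.

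The difference $E(\alpha)-\eps_2|\alpha|/h$ depends only on $\alpha$ modulo $\delta$, and is bounded below. Hence each term of (\ref{paths}) for $\alpha=k\delta$ is at most $k^{O(1)}t_k$, where
$$t_k=\frac{(h/\eps_2)^{kh}}{(kh)!}\prod_ic_i^{kn_i}.$$
The number of terms is $N_k=(kh)!/\prod(kn_i)!$, and $N_k^{1/k}\to h^h/\prod n_i^{n_i}$.

Now fix $l$. At least $N_l^{\lfloor k/l\rfloor}$ of the paths pass through all of $l\delta,2l\delta,\dots,\lfloor k/l\rfloor l\delta$. Along these the above difference is also bounded above, in terms of $l$ only, so each contributes at least $k^{-O(1)}t_k$. Letting $k\to\infty$ and then $l\to\infty$, we find
$$\lim_{k\to\infty}(k!^hJ_{k\delta})^{1/k}=(h/\eps_2)^h\prod_i(c_i/n_i)^{n_i}=A.\qedhere$$
\end{proof}

\begin{proof}[Proof of theorems~\ref{main} and~\ref{theta}]
By lemma~\ref{growth}, $Z$ is a transcendental entire function of order $1/h<1$. By (\ref{inP}) its zeros are negative. Hadamard's theorem gives the product formula.

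Comparing $Z$ with $\sum(A'q)^k/k!^h$ for $A'$ on either side of $A$, we get
\begin{equation}\label{ray}
\log Z(q;\xi)\sim h(Aq)^{1/h}=\frac{h^2\kappa}{\eps_1\eps_2}\,q^{1/h}\qquad(q\to+\infty).
\end{equation}
Valiron's theorem~\cite[Chapter 4]{Boa} states that if $\log\prod(1+q/\zeta_j)\sim bq^\varrho$ with $\zeta_j>0$ and $0<\varrho<1$, then the number of $\zeta_j\leq R$ is asymptotic to $\pi^{-1}b\sin(\pi\varrho)R^\varrho$. This gives the asymptotics of $\zeta_j$.

By homogeneity $Z(q;s\xi)=Z(s^{-2h}q;\xi)$, so (\ref{ray}) is theorem~\ref{theta} for $q>0$. If $\arg w=\theta\in(-\pi,\pi)$, then $|1+w|\geq(1+|w|)\cos(\theta/2)$. Integrating along rays and summing over the factors of $Z$, we obtain
$$|\log Z(q;s\xi)|\leq\frac{\log Z(|q|;s\xi)}{\cos(\theta/2)}.$$
So the functions $s^2\log Z(q;s\xi)$ are locally bounded on the slit plane as $s\to0$, and Vitali's theorem applies.
\end{proof}

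\subsection{The Nekrasov--Shatashvili limit}
One can also let the volume of only one of the two planes become infinite~\cite{NSh}. Fix $\eps_1$ and $a$ with $|\rho(a)|<\eps_1$ for all roots $\rho$. On $\ell^2(Q)$ consider
$$H_t=E_0-t\sum_{i=0}^rc_iS_i,$$
where $E_0$ is multiplication by $\frac12\eps_1(\gamma,\gamma)+(a,\gamma)$ and $S_i$ is translation by $\alpha_i$ modulo $\delta$. This is the periodic Toda Hamiltonian in a Fourier basis.

Braverman and Etingof~\cite[Theorem 1.6, Proposition 2.5 and \S3]{BE} show that the coefficients of $\eps_2\log Z$, as rational functions, have no pole along $\eps_2=0$. They also show that the limit $W(q)$ is the formal series for which $-qW'(q)$, with $q=t^h$, is the perturbation series of the eigenvalue $0$ of $H_0$.

\begin{theorem}\label{nslimit}
The series $W$ converges near $0$ and continues analytically to $\C\setminus(-\infty,0]$. On this domain $\eps_2\log Z\to W$ locally uniformly as $\eps_2\to0^+$. Moreover $W'(q)=\int(1+qu)^{-1}dm(u)$ for a compactly supported positive measure $m$ on $[0,\infty)$.
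\end{theorem}

\begin{proof}
The denominators of the coefficients of $\log Z$ are products of linear forms that are positive on $\cone$. Our point $(a,\eps_1,0)$ is interior to a facet of $\cone$, so among these forms only multiples of $\eps_2$ vanish there. The coefficientwise limit therefore holds at this point.

As $E_0(\gamma)>0$ for $\gamma\neq0$, the eigenvalue $0$ of $H_0$ is simple and isolated. The perturbation is bounded, so $W$ has a positive radius of convergence~\cite[Chapter VII]{Kat}.

By theorem~\ref{main}, $\eps_2Z'/Z=\int(1+qu)^{-1}dm_{\eps_2}(u)$, where $m_{\eps_2}$ is the sum of the point masses $\eps_2/\zeta_j$ at $u=1/\zeta_j$. Up to sign, the moments of $m_{\eps_2}$ converge to the Taylor coefficients of $W'$, which grow at most exponentially. By the method of moments, $m_{\eps_2}$ converges weakly to a compactly supported measure $m$. The remaining statements follow by integrating in $q$.
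\end{proof}

\subsection{Comparison}
For the classical groups, both $\M_k$ and the ADHM Uhlenbeck space map finitely and birationally onto the closure of $\M_k^\circ$ in the ADHM space of the ambient special linear group; see~\cite[\S\S5--6]{BFG}. By (V1) they have the same volume. So theorem~\ref{main} applies to the volumes computed by residues in~\cite{NS,Mar}.

The cone of convergence, which is central to the point of view of~\cite{Mar}, is invisible in the localization formulas, but some such restriction is needed in theorem~\ref{main}. For $SL_2$ with $\eps_1=\eps_2=1$ and $u=\rho(a)^2$, Nekrasov's formula gives
$$Z_1=\frac2{4-u},\qquad Z_2=\frac{33-2u}{(4-u)(9-u)^2}.$$
Our cone is $0\leq u<4$. The inequality $Z_1^2\geq2Z_2$, which holds throughout $\mathcal P$, fails for $u<-6$. So the theorem does not extend to all imaginary $a$.

Finally, the constant $\kappa$ in theorem~\ref{theta} is the group-theoretic factor in the gluino condensate of $N=1$ Yang--Mills theory, which Davies, Hollowood and Khoze~\cite{DHK} obtained from the affine Toda superpotential.

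\appendix
\section{Proof of theorem~\ref{limit}}\label{appen}

\subsection{Reductions in families}\label{families}
For $i\geq1$ let $V_i\subset L_i$ be the fundamental representation of $G$ generated by $v_i$. Let $\E$ be a $G$-bundle on $\proj^1$, trivialized at $\infty$. Following Drinfeld, a \emph{based quasi-reduction} of degree $\beta=\sum\beta_i\alpha_i$ is a collection of sections $s_i$ of $\E(V_i)$ over $\C$ such that
\begin{itemize}
\item $s_i=x^{\beta_i}(v_i+O(x^{-1}))$ at infinity, and
\item at each point $(s_i)$ lies in the closure of the $G$-orbit of $(v_i)$.
\end{itemize}
It is a $B$-reduction if no $s_i$ has a zero. In general it is obtained from a $B$-reduction of degree $\beta-\gamma$, with $\gamma\in Q_+$, by multiplying the sections by monic polynomials of degrees $\gamma_i$.

For a family of such bundles over a variety $S$, the quasi-reductions form a space $Y^\beta\to S$ of finite type, and the reductions form an open subset $Y^{\beta,\circ}$. Call $\beta$ \emph{large} if $\rho(\beta)$ is sufficiently large, in terms of the family, for every simple root $\rho$.

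\begin{lemma}\label{dim}
For large $\beta$, the map $Y^{\beta,\circ}\to S$ is smooth of relative dimension $2|\beta|$, and the fibers of $Y^\beta\setminus Y^{\beta,\circ}\to S$ have dimension less than $2|\beta|$.
\end{lemma}

\begin{proof}
Deformations of a based reduction of degree $\beta'$ are governed by the cohomology of $N(-\infty)$, where $N$ is the bundle associated with $\mathfrak g/\mathfrak b$. The bundle $N$ is filtered by line bundles of degrees $\rho(\beta')$, $\rho>0$. So $\chi(N(-\infty))=2|\beta'|$, and $h^1(N(-\infty))=0$ if $\beta'$ is dominant. This proves the first claim.

As $N$ is a quotient of $\E(\mathfrak g)$, we always have $h^1(N(-\infty))\leq C$, with $C$ depending only on the family. The quasi-reductions with a given $\gamma\neq0$ form a set of dimension at most
$$|\gamma|+2|\beta-\gamma|+h^1=2|\beta|-|\gamma|+h^1.$$
This is less than $2|\beta|$ if $|\gamma|>C$. If $|\gamma|\leq C$, then $\beta-\gamma$ is dominant for large $\beta$, and $h^1=0$.
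\end{proof}

Suppose now that the family is $\TT$-equivariant, that $\beta$ is large, and that $Y^\beta$ is proper over a conical variety. For an invariant irreducible closed $V\subset S$ let $\widetilde V$ be the closure of $Y^{\beta,\circ}|_V$ in $Y^\beta$, taken as a reduced cycle. Put $\ell_\beta(V)=\vol\widetilde V$, and extend $\ell_\beta$ linearly. For a rational function $f\neq0$ of weight $\chi$ on $V$ we have
\begin{equation}\label{elldiv}
\ell_\beta(\dv f)=\chi(\xi)\,\ell_\beta(V).
\end{equation}
Indeed, on $Y^{\beta,\circ}|_V$ the divisor of $f$ is the smooth pull-back of $\dv f$. By lemma~\ref{dim}, any prime divisor of $\widetilde V$ outside this open set dominates $V$, so $f$ has order zero along it. Now apply (V2).

\subsection{A family over the Uhlenbeck space}
Let $p(x)$ be the $v_0$-component of $\sigma_0$. It is monic of degree $k$, with coefficients in $\C[\M_k]$. The big cell of $\mathcal G$ is the locus where the $v_0$-component is non-zero. It is a free orbit of $G_1=\ker(G[[y^{-1}]]\to G)$, it is closed in the corresponding affine chart of $\proj(L_0)$, and its preimage in $\mathcal F$ is $G_1\times G/B$.

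Away from the zeros of $p$, a point of $\M_k^\circ$ therefore gives a map $g(x)$ to $G_1$, whose coordinates lie in $\C[\M_k][x,p^{-1}]$. It also gives there a trivialization of the restriction $\E$ of the bundle to $y=0$. Write a based reduction $(s_i)$ of $\E$ in this trivialization. Then
\begin{equation}\label{pluck}
\sigma_i=p^{n_i}\,g\cdot s_i\qquad(i\geq1).
\end{equation}
This holds because $L_i$ has level $n_i$: the tautological line of $L_i$ on $\mathcal F$ is the $n_i$-th power of that of $L_0$, tensored with the tautological line in $\E(V_i)$. Under this identification $\sigma_i$ and $\sigma_0^{n_i}\otimes s_i$ are nowhere vanishing sections over $\C$ with the same leading term, so they are equal.

By (\ref{pluck}), $p^{n_i}s_i$ is the $V_i$-component of $\sigma_i$. Fix $m\geq\max n_i$, and let $R\subset\C[\U_{k\delta+\beta}]$ be the subring generated by $\C[\M_k]$ and the coefficients of the polynomials $p^ms_i$. By (\ref{pluck}) again, every component of $\sigma_i$ lies in $R[x,p^{-1}]$. It is also a polynomial, and $p$ is monic, so it lies in $R[x]$. Hence $R=\C[\U_{k\delta+\beta}]$. In other words, $(p^ms_i)$ defines a closed embedding
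\begin{equation}\label{embed}
\U_{k\delta+\beta}\subset\M_k\times\U_{\beta'},\qquad\beta'=\beta+km(\alpha_1+\dots+\alpha_r).
\end{equation}

The Beilinson--Drinfeld Grassmannian parametrizes a monic polynomial $p$ of degree $k$ together with a $G$-bundle on $\proj^1$ trivialized away from its zeros. It is ind-projective over the space of polynomials~\cite[\S3.1]{Zhu}. Let $S_k$ be the closure of $\M_k^\circ$ in its fiber product with $\M_k$. Then $S_k\to\M_k$ is projective and birational, and $S_k$ carries an equivariant family extending $\E$.

Choose $m$ so large that $p^m\E(V_i)\subset V_i[x]$ over $\C$ throughout this family. Then $Y^\beta$ is closed in $S_k\times\U_{\beta'}$, and hence proper over $\M_k\times\U_{\beta'}$. Over $\M_k^\circ$ the space $Y^{\beta,\circ}$ is $\U^\circ_{k\delta+\beta}$. By (\ref{embed}), for large $\beta$ the variety $\widetilde S_k$ maps properly and birationally onto $\U_{k\delta+\beta}$. So (V1) gives
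$$\vol S_k=Z_k,\qquad\ell_\beta(S_k)=J_{k\delta+\beta}.$$

Over the vertex of $\M_k$ we have $p=x^k$, so the fiber of $S_k$ there lies in the affine Grassmannian of $G$ at $x=0$. Choose a Schubert variety $X$ containing these fibers for all $k\leq K$.

If an invariant irreducible $V\subset S_k$ is not contained in this fiber, then some function of positive weight on $\M_k$ is non-zero on $V$. Using (V2) and (\ref{elldiv}), and inducting on the dimension, we find numbers $c_V$ independent of $\beta$ such that
\begin{equation}\label{reduce}
Z_k=\sum_Vc_V\vol V,\qquad J_{k\delta+\beta}=\sum_Vc_V\,\ell_\beta(V).
\end{equation}
Here $V$ runs over finitely many invariant irreducible subvarieties of $X$. It remains to find a sequence of large $\beta$ along which $\ell_\beta(V)/J_\beta\to\vol V$ for every such $V$.

\subsection{Subvarieties of the affine Grassmannian}
Choose a strictly dominant $\nu=\sum\nu_i\alpha_i\in Q_+$ such that, over $\C$,
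$$x^{2\nu_i}V_i[x]\subset x^{\nu_i}\E(V_i)\subset V_i[x]$$
for all $\E\in X$. Multiplication by $x^{\nu_i}$ identifies the space $Y^\beta$ of the family $X$ with the closed subset
$$\{(\E,s'):\ s'_i\in x^{\nu_i}\E(V_i)\text{ for all }i\}\subset X\times\U_{\beta+\nu}.$$
In particular section~\ref{families} applies to $X$.

\begin{lemma}\label{small}
Let $V\subset X$ be invariant, irreducible and closed, of dimension $d$. There is a constant $C$ such that for all large $\beta$
$$0\leq\ell_\beta(V)\leq C|\beta|^{2|\nu|-d}J_{\beta+\nu}.$$
\end{lemma}

\begin{proof}
The conditions on $s'$ depend only on its image in the vector space $H=\bigoplus_iV_i[x]/x^{2\nu_i}$. They define a closed subset $I\subset V\times H$ that does not depend on $\beta$. The finite fibers of $I\to H$ have bounded cardinality.

The image $I'$ of $I$ in $H$ is closed, and is stable under $\TT$ and under rescaling each summand. So it is cut out by finitely many polynomials that are homogeneous for both actions. The coefficients of $s'$ have weights $O(|\beta|)$ on $\U_{\beta+\nu}$. Hence these polynomials pull back to weight vectors of weights $O(|\beta|)$.

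Their common zero locus $D\subset\U_{\beta+\nu}$ is the image of $Y^\beta|_V$, and by lemma~\ref{dim} both $D$ and $Y^\beta|_V$ have dimension at most $2|\beta|+d$. The push-forward of $\widetilde V$ is therefore a combination of those components of $D$ that have exactly this dimension, that is, codimension $2|\nu|-d$. Over a general point of such a component the fiber of $Y^\beta|_V$ is finite, and it is a fiber of $I\to H$. So the multiplicities are bounded independently of $\beta$. Now apply (V1) and lemma~\ref{bezout}.
\end{proof}

By (\ref{quad}) and (\ref{paths}), $J_\beta\leq C_0^{|\beta|}/|\beta|!^2$ for $\beta\in Q_+$, and so $J_{n\nu}\leq C_1^n/n!^{2|\nu|}$ for some constant $C_1$. It follows that
$$J_{(n+1)\nu}\leq2C_1(n+1)^{-2|\nu|}J_{n\nu}$$
for infinitely many $n$. Let $\beta=n\nu$ run through these values. It is eventually large, since $\nu$ is strictly dominant.

If $d=\dim V\geq1$, lemma~\ref{small} gives $\ell_\beta(V)/J_\beta=O(n^{-d})$, which tends to $0=\vol V$.

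If $d=0$, then $V$ is a fixed point. For the base point of $X$ the bundle is trivial, and $\ell_\beta(V)=J_\beta$. Any other fixed point is joined to the base point by a chain of invariant projective lines in $X$. By (\ref{elldiv}), the values of $\ell_\beta$ at the two ends of such a line differ by a fixed multiple of its value on the line, which is $O(J_\beta/n)$. Hence $\ell_\beta(V)/J_\beta\to1=\vol V$.

Together with (\ref{reduce}), this proves theorem~\ref{limit}.\qed

\begin{thebibliography}{DHK03}

\bibitem[ABT22]{ABT}
P.~Arnaudo, G.~Bonelli, and A.~Tanzini.
On the convergence of Nekrasov functions.
arXiv:2212.06741.

\bibitem[BE06]{BE}
A.~Braverman and P.~Etingof.
Instanton counting via affine Lie algebras II: from Whittaker vectors to the Seiberg--Witten prepotential.
In {\em Studies in Lie theory}, Progr. Math. 243, pages 61--78. Birkh\"auser, 2006.

\bibitem[BF14]{BF}
A.~Braverman and M.~Finkelberg.
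Semi-infinite Schubert varieties and quantum $K$-theory of flag manifolds.
{\em J. Amer. Math. Soc.}, 27:1147--1168, 2014.

\bibitem[BFG06]{BFG}
A.~Braverman, M.~Finkelberg, and D.~Gaitsgory.
Uhlenbeck spaces via affine Lie algebras.
In {\em The unity of mathematics}, Progr. Math. 244, pages 17--135. Birkh\"auser, 2006.

\bibitem[Boa54]{Boa}
R.~P. Boas.
{\em Entire functions}. Academic Press, 1954.

\bibitem[Bra04]{Bra}
A.~Braverman.
Instanton counting via affine Lie algebras I: equivariant $J$-functions of (affine) flag manifolds and Whittaker vectors.
In {\em Algebraic structures and moduli spaces}, CRM Proc. Lecture Notes 38, pages 113--132. Amer. Math. Soc., 2004.

\bibitem[Bri97]{Bri}
M.~Brion.
Equivariant Chow groups for torus actions.
{\em Transform. Groups}, 2:225--267, 1997.

\bibitem[Das71]{Das}
R.~Dashen.
Some features of chiral symmetry breaking.
{\em Phys. Rev. D}, 3:1879--1889, 1971.

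\bibitem[DHK03]{DHK}
N.~M. Davies, T.~J. Hollowood, and V.~V. Khoze.
Monopoles, affine algebras and the gluino condensate.
{\em J. Math. Phys.}, 44:3640--3656, 2003.

\bibitem[FM18]{FM}
G.~Felder and M.~M\"uller-Lennert.
Analyticity of Nekrasov partition functions.
{\em Comm. Math. Phys.}, 364:683--718, 2018.

\bibitem[HL72]{HL}
O.~J. Heilmann and E.~H. Lieb.
Theory of monomer-dimer systems.
{\em Comm. Math. Phys.}, 25:190--232, 1972.

\bibitem[Kah01]{Kah}
J.~Kahn.
Range of cube-indexed random walk.
{\em Israel J. Math.}, 124:189--201, 2001.

\bibitem[Kat66]{Kat}
T.~Kato.
{\em Perturbation theory for linear operators}. Springer, 1966.

\bibitem[LF26]{LF}
B.~Le~Floch.
Convergence of Nekrasov instanton sum for unitary quivers.
arXiv:2606.31953.

\bibitem[Mar08]{Mar}
J.~Martens.
Equivariant volumes of non-compact quotients and instanton counting.
{\em Comm. Math. Phys.}, 281:827--857, 2008.

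\bibitem[Nek03]{Nek}
N.~A. Nekrasov.
Seiberg--Witten prepotential from instanton counting.
{\em Adv. Theor. Math. Phys.}, 7:831--864, 2003.

\bibitem[NO06]{NO}
N.~A. Nekrasov and A.~Okounkov.
Seiberg--Witten theory and random partitions.
In {\em The unity of mathematics}, Progr. Math. 244, pages 525--596. Birkh\"auser, 2006.

\bibitem[NS04]{NS}
N.~Nekrasov and S.~Shadchin.
ABCD of instantons.
{\em Comm. Math. Phys.}, 252:359--391, 2004.

\bibitem[NS09]{NSh}
N.~A. Nekrasov and S.~L. Shatashvili.
Quantization of integrable systems and four dimensional gauge theories.
arXiv:0908.4052.

\bibitem[NY05]{NY}
H.~Nakajima and K.~Yoshioka.
Instanton counting on blowup. I. 4-dimensional pure gauge theory.
{\em Invent. Math.}, 162:313--355, 2005.

\bibitem[Ros89]{Ros}
W.~Rossmann.
Equivariant multiplicities on complex varieties.
{\em Ast\'erisque}, 173--174:313--330, 1989.

\bibitem[Sto20]{Sto}
J.~Stout.
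Instanton expansions and phase transitions.
arXiv:2012.11605.

\bibitem[Wit80]{Wit}
E.~Witten.
Large $N$ chiral dynamics.
{\em Ann. Physics}, 128:363--375, 1980.

\bibitem[YL52]{YL}
C.~N. Yang and T.~D. Lee.
Statistical theory of equations of state and phase transitions, I and II.
{\em Phys. Rev.}, 87:404--419, 1952.

\bibitem[Zhu17]{Zhu}
X.~Zhu.
An introduction to affine Grassmannians and the geometric Satake equivalence.
In {\em Geometry of moduli spaces and representation theory}, IAS/Park City Math. Ser. 24, pages 59--154. Amer. Math. Soc., 2017.

\end{thebibliography}
\end{document}
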